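\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,mathrsfs,xspace}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmintro}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{notn}{Notation}

\newcommand{\ol}{\overline}
\newcommand{\defbold}{\textbf}
\newcommand{\inv}{^{-1}}
\newcommand{\tdlc}{t.d.l.c.\@\xspace}
\newcommand{\tdlcsc}{t.d.l.c.s.c.\@\xspace}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\ms}[1]{\mathscr{#1}}

\begin{document}

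\title{Finitely generated dense subgroups of totally disconnected, locally compact groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a compactly generated, second-countable, totally disconnected, locally compact (\tdlc) group. We show that the closed subgroup generated by one cocompact subgroup and a Haar-random conjugate of another almost surely contains the discrete residual of $G$. It follows that a second-countable locally compact group has a finitely generated dense subgroup if and only if it is compactly generated and its discrete quotients need only boundedly many generators. In particular, every compactly generated, topologically simple, locally compact group has a finitely generated dense subgroup; if the group is nondiscrete and totally disconnected, a bounded number of conjugates of any nontrivial element will do. In the other direction, for every $k$ we construct a nondiscrete, compactly generated, simple \tdlc group in which any $k$ elements lie in a proper open subgroup.
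\end{abstract}

\tableofcontents

\section{Introduction}

The usual finiteness hypothesis in the structure theory of totally disconnected, locally compact (\tdlc) groups is compact generation. A stronger condition is to be \defbold{topologically finitely generated}, that is, to have a finitely generated dense subgroup. The two conditions differ for profinite groups, and also for groups that are close to simple: $\mathrm{PGL}_2(\bF_2(\!(t)\!))$ is compactly generated, but it maps continuously onto elementary abelian $2$-groups of every finite rank.

The decomposition theory of Caprace--Monod \cite{CM} gives a central place to the class $\ms{S}$ of nondiscrete, compactly generated, topologically simple \tdlc groups; see \cite{CRW} and the survey \cite{CW}. Their connected counterparts, the simple Lie groups, have dense subgroups on two generators \cite{Kuranishi}. Within $\ms{S}$, finitely generated dense subgroups have been found one family at a time, for instance for automorphism groups of regular trees \cite{AG}, for Neretin groups \cite{GL} and for many Kac--Moody groups \cite{CR}. To our knowledge, it was not known whether all groups in $\ms{S}$ are topologically finitely generated, nor whether any of them needs more than two generators.

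In this article we answer both questions, and we determine exactly which second-countable locally compact groups are topologically finitely generated. The positive results come from a theorem on subgroups in general position, which we deduce from Reid's work \cite{Reid} on distal actions on coset spaces. We abbreviate `\tdlc and second-countable' to `\tdlcsc'.

\begin{defn}
Let $G$ be a \tdlc group. A set $S \subseteq \Aut(G)$ is \defbold{equicontinuous} if $\bigcap_{s \in S}s\inv(U)$ is an identity neighbourhood whenever $U$ is, and $H \le \Aut(G)$ is \defbold{equicontinuously generated} if it is generated by an equicontinuous set $S = S\inv$. The \defbold{discrete residual} $\Res_G(H)$ is the set of elements that lie in every open $H$-invariant subgroup of $G$. Subgroups of $G$ act on $G$ by conjugation, and we put $\Res(G) := \Res_G(G)$.

A subgroup $B$ of $G$, not necessarily closed, is \defbold{cocompact} if $G = CB$ for some compact set $C$.
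\end{defn}

\begin{thmintro}[See \S\ref{sec:mainthm}]\label{intro:position}
Let $G$ be a \tdlcsc group, let $A$ be a subgroup with equicontinuously generated action on $G$ (for example, a compactly generated subgroup) and let $R = \Res_G(A)$. Let $B \le G$, and for $g \in G$ write
\[
J(g) := \ol{\langle A, gBg\inv \rangle}.
\]
\begin{enumerate}[(i)]
\item If $B$ is cocompact, then $\{r \in R \mid R \le J(r)\}$ is a conull $G_\delta$ subset of $R$.
\item If $B$ is cocompact or $\ol{B}$ has finite covolume, then $\{g \in G \mid R \le J(g)\}$ is a conull $G_\delta$ subset of $G$.
\end{enumerate}
\end{thmintro}

This can be read as a strong approximation theorem. If $G$ is compactly generated and $A$ and $B$ are cocompact, then almost surely $J(g)$ is determined by its images in the finite quotients of $G$ (Corollary~\ref{cor:approximation}). When $B$ is a lattice, the conclusion is familiar from the Mautner phenomenon and Moore's ergodicity theorem \cite{Moore}. For a general cocompact subgroup there is no invariant measure on $G/\ol{B}$, and every double coset $AgB$ can be nowhere dense (Example~\ref{ex:sharp}(i)).

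\begin{defn}
For a topological group $G$, let $d(G)$ be the least number of generators of a dense subgroup, with $d(G) = \infty$ if no finite number suffices. Let $\delta(G)$ be the supremum of $d(G/N)$ over the open normal subgroups $N$ of $G$. If $G$ is a compactly generated \tdlc group, let $c(G)$ be the least number of generators of a cocompact subgroup, and let $\deg(G)$ be the least degree of a Cayley--Abels graph for $G$.
\end{defn}

It is easy to see that $c(G) \le \deg(G) < \infty$ (Lemma~\ref{lem:cocompact}). The next theorem says that, once $G$ is compactly generated, the only obstruction to topological finite generation comes from the discrete quotients.

\begin{thmintro}[See \S\ref{sec:characterization}]\label{intro:characterization}
A second-countable locally compact group $G$ is topologically finitely generated if and only if $G$ is compactly generated and $\delta(G) < \infty$. If $G$ is a compactly generated \tdlcsc group, then
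\[
\max\{c(G),\delta(G)\} \le d(G) \le c(G) + \max\{\delta(G),1\}.
\]
\end{thmintro}

\begin{thmintro}[See \S\ref{sec:conjugates}]\label{intro:simple}
Every compactly generated, topologically simple, locally compact group is topologically finitely generated. Moreover, the following hold for every $G \in \ms{S}$.
\begin{enumerate}[(i)]
\item We have $d(G) \le \deg(G)+1$.
\item There is an integer $m$, depending only on $G$, such that every nontrivial element of $G$ has $m$ conjugates that generate a dense subgroup.
\end{enumerate}
\end{thmintro}

In contrast with simple Lie groups, the groups in $\ms{S}$ admit no absolute bound on the number of generators. The failure is already visible at the level of open subgroups.

\begin{thmintro}[See \S\ref{sec:large_rank}]\label{intro:large_rank}
For every positive integer $k$ there is an abstractly simple group $G \in \ms{S}$ such that any $k$ elements of $G$ are contained in a proper open subgroup. In particular, $k < d(G) < \infty$.
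\end{thmintro}

For discrete groups, a finitely generated simple group that needs more than two generators was constructed by Guba \cite{Guba}. The groups in Theorem~\ref{intro:large_rank} are box products in the sense of Smith \cite{Smith}, and the lower bound is proved by folding, in the manner of Stallings \cite{Stallings} and Dunwoody \cite{Dunwoody}.

Theorem~\ref{intro:position} also yields a finiteness property of the discrete residual itself, although this group need not be compactly generated.

\begin{thmintro}[See \S\ref{sec:residual}]\label{intro:residual}
Let $G$ be a \tdlcsc group and let $H \le \Aut(G)$ be equicontinuously generated. Then $\Res_G(H)$ has a dense subgroup generated by finitely many $H$-orbits. Consequently, if $A$ is a finitely generated subgroup of $G$, then the intersection of the open subgroups containing $A$ is topologically finitely generated.
\end{thmintro}

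Finally, we consider random generators. Identify $G^n$ with the set of homomorphisms from the free group $F_n$ to $G$, so that $\Aut(F_n)$ acts on $G^n$ preserving the class of Haar measure. Part (ii) below is modelled on theorems of Glasner \cite{Glasner} and Gelander--Minsky \cite{GM}, which treat particular families of groups under weaker restrictions on $n$.

\begin{thmintro}[See \S\ref{sec:random}]\label{intro:random}
Let $G$ be a compactly generated \tdlcsc group with no nontrivial discrete quotient, for example a group in $\ms{S}$.
\begin{enumerate}[(i)]
\item Let $\mu$ be an absolutely continuous probability measure on $G$ whose support generates a dense subgroup. The probability that $n$ independent samples from $\mu$ fail to generate a dense subgroup tends to $0$ exponentially in $n$.
\item Let $k \ge \max\{c(G),2\}$ and $n \ge 2k$. Let $\mc{X} \subseteq G^n$ consist of the homomorphisms that send some free factor of $F_n$ of rank $k$ onto a cocompact subgroup. Then $\mc{X}$ is nonempty and open, almost all of its members have dense image, and $\Aut(F_n)$ acts ergodically on $\mc{X}$.
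\end{enumerate}
\end{thmintro}

The idea behind Theorem~\ref{intro:position} is as follows. A measurable function of $g$ hardly notices a very small change in $g$. On the other hand, conjugation by $A$ can make that change large, and multiplication by $B$ brings the result back to a fixed compact set. Perturbations far from a base vertex are used in a similar spirit by Ab\'ert and Glasner \cite{AG}, in a setting where local actions can be prescribed independently. In general there is no such independence. It is not even known whether every group in $\ms{S}$ has a nontrivial contraction group (see \cite{CRW} and \cite[\S3.4]{Reid}), and we do not settle that question. We show instead that the elements of $R$ that almost surely belong to $J(g)$ form a subgroup with distal coset space; Reid's theorem then forces this subgroup to be $R$.

\begin{notn}
Topological groups are Hausdorff. The terms `conull' and `almost all' refer to Haar measure on the group in question. We write $C_2$ for the group of order $2$ and $b_1(Y)$ for the first Betti number of a finite graph $Y$. Graphs may have multiple edges and loops.
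\end{notn}

\section{Subgroups in general position}

\subsection{Preliminaries on the discrete residual}

\begin{defn}
Let $H$ act by homeomorphisms on a Hausdorff space $X$. A pair $(x,x')$ of points is \defbold{proximal} if the closure of its orbit in $X \times X$ meets the diagonal. The action is \defbold{distal} if $x = x'$ for every proximal pair $(x,x')$.
\end{defn}

Our definition of an equicontinuous set of automorphisms agrees with that of \cite{Reid}, by \cite[Lemma~2.5]{Reid}. The automorphisms induced by a compact subset of $G$ form an equicontinuous set. We will use the following two results.

\begin{thm}[{Reid, \cite[Proposition~3.6 and Theorem~3.5]{Reid}}]\label{thm:reid}
Let $G$ be a \tdlc group, let $H \le \Aut(G)$ be equicontinuously generated and let $R = \Res_G(H)$.
\begin{enumerate}[(i)]
\item If $K$ is a closed $H$-invariant subgroup of $R$ and $H$ acts distally on $R/K$, then $K = R$. In particular, $R$ has no proper open $H$-invariant subgroup.
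\item If $H$ is induced by a subgroup $A$ of $G$, then the open subgroups of $G$ containing $A$ have intersection $\ol{AR}$.
\end{enumerate}
\end{thm}

\begin{thm}[{Caprace--Monod, \cite[Corollary~4.1]{CM}}]\label{thm:CM}
Let $G$ be a compactly generated \tdlc group. Then $G/\Res(G)$ is a \defbold{SIN group}, that is, its compact open normal subgroups form a base of identity neighbourhoods.
\end{thm}

\subsection{Cocompact subgroups}

A \defbold{Cayley--Abels graph} for a \tdlc group $G$ is a connected locally finite graph on which $G$ acts vertex-transitively with compact open vertex stabilizers. Such a graph exists exactly when $G$ is compactly generated (see \cite[\S2.E]{CH}). A subgroup of $G$ is then cocompact if and only if it has finitely many orbits of vertices. Write $\mc{C}_k(G)$ for the set of $k$-tuples in $G$ that generate a cocompact subgroup. The next lemma is standard; compare \cite[Proposition~4.1]{CRW}.

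\begin{lem}\label{lem:cocompact}
Let $G$ be a compactly generated \tdlc group.
\begin{enumerate}[(i)]
\item Every closed cocompact subgroup $A$ of $G$ is compactly generated and satisfies $\Res_G(A) = \Res(G)$.
\item Every dense subgroup of $G$ contains a cocompact subgroup of $G$ generated by at most $\deg(G)$ elements.
\item The set $\mc{C}_k(G)$ is open in $G^k$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) For compact generation, see \cite[Proposition~2.C.8]{CH}. Write $G = CA$ with $C$ compact. If $O$ is an open subgroup normalized by $A$, then its normal core in $G$ is $\bigcap_{c \in C}cOc\inv$, which is open. Hence $\Res(G) \le \Res_G(A)$, and the reverse inclusion is immediate.

(ii) Fix a vertex $v$ of a Cayley--Abels graph of degree $\deg(G)$. For each neighbour $w$ of $v$, the elements sending $v$ to $w$ form a nonempty open set, so we can choose such an element $g_w$ in the dense subgroup. Let $A$ be generated by the elements $g_w$. The orbit $Av$ contains the neighbours of $v$, hence the neighbours of each of its vertices. As the graph is connected, $A$ is vertex-transitive.

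(iii) Let $t \in \mc{C}_k(G)$, and let $Y$ be a finite set of vertices meeting every $\langle t \rangle$-orbit. Each neighbour $z$ of a vertex of $Y$ satisfies an equation $z = w(t)y$, where $y \in Y$ and $w \in F_k$. These finitely many equations continue to hold for all $t'$ in a neighbourhood of $t$. For such $t'$, the set $\langle t' \rangle Y$ contains the neighbours of each of its vertices, so it contains every vertex.
\end{proof}

\subsection{Measurable families of closed sets}

The next lemma gives the precise sense in which a measurable family of closed sets is insensitive to small changes of the parameter.

\begin{lem}\label{lem:continuity}
Let $P$ be a \tdlcsc group and let $X$ be a second-countable space. For each $g \in P$ let $D(g)$ be a closed subset of $X$, and suppose that
\[
E_O := \{g \in P \mid D(g) \cap O \neq \emptyset\}
\]
is a Borel set for every open $O \subseteq X$. Let $y_n \rightarrow 1$ in $P$. After replacing $(y_n)$ by a subsequence, almost every $g \in P$ has the following property: whenever $x_n \in D(y_ng)$ for all $n$, every accumulation point of $(x_n)$ lies in $D(g)$.
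\end{lem}

\begin{proof}
Let $\mc{B}$ be a countable base for $X$ and let $V$ be a compact open subgroup of $P$. We may assume that $y_n \in V$ for all $n$. There are countably many sets of the form $E_O \cap Vg$ with $O \in \mc{B}$ and $g \in P$. Their indicator functions are integrable, and left translation is continuous on $L^1(P)$. By a diagonal argument we can therefore pass to a subsequence such that, for almost all $g$,
\[
1_{E_O}(y_ng) \rightarrow 1_{E_O}(g) \quad \text{for all } O \in \mc{B}.
\]
Fix such an element $g$ and let $x \notin D(g)$. There is $O \in \mc{B}$ that contains $x$ and is disjoint from $D(g)$. Then $O$ is disjoint from $D(y_ng)$ for all large $n$, so $x$ is not an accumulation point of $(x_n)$.
\end{proof}

\subsection{A distal coset space}\label{sec:mainthm}

\begin{proof}[Proof of Theorem~\ref{intro:position}]
We may assume that $B$ is closed. We prove the two parts together, setting $P = R$ for part (i) and $P = G$ for part (ii). The hypothesis on $B$ enters only through the following recurrence property.
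\begin{quote}
$(*)$ Let $(q_n)$ be a sequence in $G$. For almost all $g \in P$, there are elements $b_n \in B$ such that $(q_ngb_n)$ has an accumulation point in $G$.
\end{quote}
If $B$ is cocompact, this holds for every $g$. Otherwise $P = G$ and there is an invariant probability measure on $G/B$. Given $\epsilon > 0$, take a compact set $C \subseteq G$ such that $CB/B$ has measure at least $1-\epsilon$. The points that lie in $q\inv_nCB/B$ for infinitely many $n$ form a set of measure at least $1-\epsilon$. Since $\epsilon$ is arbitrary and null sets in $G/B$ have null preimage in $G$, we obtain $(*)$.

For $g \in P$, put
\[
D(g) := J(g)g.
\]
This is a closed set. It is invariant under right multiplication by $B$, because $gBg\inv \le J(g)$. An open set $O$ meets $J(g)$ if and only if it contains a product
\[
a_1(gb_1g\inv) \cdots a_l(gb_lg\inv) \qquad (a_i \in A, \; b_i \in B),
\]
and this is an open condition on $g$. In the same way, $D(g) \cap O \neq \emptyset$ is an open condition on $g$. Now $J(g)$ contains a given subset of $G$ exactly when it meets every member of a countable base that meets that subset. Hence $\{g \in P \mid R \le J(g)\}$ is a $G_\delta$ set, and it remains to show that it is conull.

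Define
\[
K := \{x \in R \mid x \in J(g) \text{ for almost all } g \in P\}.
\]
Each $J(g)$ is a closed subgroup containing $A$, and a countable union of null sets is null. Thus $K$ is a closed $A$-invariant subgroup of $R$. By considering a countable dense subset of $K$, we see that
\[
P_0 := \{g \in P \mid K \le J(g)\}
\]
is conull. So we need to prove that $K = R$. By Theorem~\ref{thm:reid}(i), it is enough to prove that $A$ acts distally on $R/K$.

Let $(xK,x'K)$ be a proximal pair in $R/K$ and let $\omega = x\inv x'$. Since $R$ is first-countable and the map $R \rightarrow R/K$ is open, there are sequences $a_n \in A$ and $k_n,k'_n \in K$ such that $a_nxa\inv_nk_n$ and $a_nx'a\inv_nk'_n$ converge to the same element of $R$. Therefore
\[
y_n := k\inv_na_n\omega a\inv_nk'_n \rightarrow 1,
\]
where $y_n \in R \le P$. Setting $p_n = a\inv_nk_n$ and $q_n = a\inv_nk'_n$, we have
\begin{equation}\label{eq:key}
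\omega q_n = p_ny_n, \qquad p_n,q_n \in AK.
\end{equation}
Pass to a subsequence as in Lemma~\ref{lem:continuity}. Then almost every $g \in P$ satisfies all of the following: $g$ and all the elements $y_ng$ belong to $P_0$; the conclusion of Lemma~\ref{lem:continuity} holds at $g$; and the conclusion of $(*)$ holds at $g$.

Fix such an element $g$, take $b_n \in B$ as in $(*)$ and let $c$ be an accumulation point of $c_n := q_ngb_n$. Both $J(g)$ and $J(y_ng)$ contain $AK$. Using (\ref{eq:key}), we obtain
\[
c_n \in J(g)gB = D(g), \qquad \omega c_n = p_n(y_ng)b_n \in J(y_ng)y_ngB = D(y_ng).
\]
The first of these gives $c \in D(g)$, because $D(g)$ is closed. The second gives $\omega c \in D(g)$, by Lemma~\ref{lem:continuity}. Hence
\[
\omega = (\omega c)c\inv \in D(g)D(g)\inv = J(g).
\]
This holds for almost all $g \in P$, so $\omega \in K$ and $xK = x'K$. Thus the action is distal, as required.
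\end{proof}

\begin{cor}\label{cor:approximation}
Let $G$ be a compactly generated \tdlcsc group, let $R = \Res(G)$ and let $A$ and $B$ be cocompact subgroups of $G$.
\begin{enumerate}[(i)]
\item For every $g \in G$, we have $R \le \ol{\langle A,rg \rangle}$ for almost all $r \in R$.
\item For almost all $g \in G$, the group $\ol{\langle A,gBg\inv \rangle}$ is an intersection of open subgroups of finite index in $G$.
\item If $G$ has no proper open subgroup of finite index, then $\langle A,gBg\inv \rangle$ and $\langle A,g \rangle$ are dense in $G$ for almost all $g \in G$.
\end{enumerate}
\end{cor}

\begin{proof}
We may assume that $A$ is closed. By Lemma~\ref{lem:cocompact}(i), Theorem~\ref{intro:position} applies to $A$, and $\Res_G(A) = R$.

Part (i) is Theorem~\ref{intro:position}(i) with $gAg\inv$ in the role of $B$. For (ii), Theorem~\ref{intro:position}(ii) shows that for almost all $g$, the closed cocompact subgroup $J = \ol{\langle A,gBg\inv \rangle}$ contains $R = \Res_G(J)$. By Theorem~\ref{thm:reid}(ii), $J$ is then an intersection of open subgroups. These are cocompact, so they have finite index. Part (iii) follows from (ii), since $\langle A,g \rangle \ge \langle A,gAg\inv \rangle$.
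\end{proof}

\section{Topological finite generation}

\subsection{SIN groups}

For SIN groups, the number of generators is determined by the discrete quotients, just as it is for profinite groups. The reason is a classical lemma, whose proof we recall.

\begin{lem}[Gasch\"utz, \cite{Gaschutz}]\label{lem:gaschutz}
Let $\Gamma$ be a group generated by $k$ elements and let $N$ be a finite normal subgroup. Then every generating $k$-tuple of $\Gamma/N$ lifts to a generating $k$-tuple of $\Gamma$.
\end{lem}

\begin{proof}
Call $\Lambda \le \Gamma$ a supplement if $\Lambda N = \Gamma$. For a generating $k$-tuple $t$ of $\Gamma/N$ and a supplement $\Lambda$, let $f_t(\Lambda)$ be the number of lifts of $t$ that generate $\Lambda$. The sum of $f_t(\Lambda')$ over the supplements $\Lambda' \le \Lambda$ is $|\Lambda \cap N|^k$. By induction on $|\Lambda \cap N|$, it follows that $f_t(\Lambda)$ does not depend on $t$. Finally, $f_t(\Gamma) > 0$ for at least one $t$.
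\end{proof}

\begin{lem}\label{lem:SIN}
Let $G$ be a \tdlcsc SIN group. Then $d(G) = \delta(G)$.
\end{lem}

\begin{proof}
Certainly $d(G) \ge \delta(G)$, so suppose that $k = \delta(G)$ is finite. Let $V_1 \ge V_2 \ge \dots$ be compact open normal subgroups forming a base of identity neighbourhoods. By Lemma~\ref{lem:gaschutz}, we can choose generating $k$-tuples of the groups $G/V_n$ so that each lifts the previous one. By compactness they are all images of a single $k$-tuple in $G$, which generates a dense subgroup.
\end{proof}

\subsection{A characterization by discrete quotients}\label{sec:characterization}

\begin{proof}[Proof of Theorem~\ref{intro:characterization}]
Suppose first that $G$ is a compactly generated \tdlcsc group. A dense subgroup is cocompact and maps onto every discrete quotient, which gives the lower bound on $d(G)$.

For the upper bound, we may suppose that $k = \max\{\delta(G),1\}$ is finite. Let $R = \Res(G)$. By Theorem~\ref{thm:CM} and Lemma~\ref{lem:SIN}, there are $g_1,\dots,g_k \in G$ whose images generate a dense subgroup of $G/R$. Let $A$ be a cocompact subgroup generated by $c(G)$ elements. By Corollary~\ref{cor:approximation}(i), there is $r \in R$ such that $R \le \ol{\langle A,rg_1 \rangle}$. The closure of $\langle A,rg_1,g_2,\dots,g_k \rangle$ then contains $R$ and has dense image in $G/R$, so it is equal to $G$. Thus $d(G) \le c(G)+k$.

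Now let $G$ be any second-countable locally compact group. If a finite set $F$ generates a dense subgroup, then $\delta(G) \le |F|$. Moreover, $F$ together with a compact identity neighbourhood generates an open dense subgroup, so $G$ is compactly generated.

Conversely, suppose that $G$ is compactly generated and $\delta(G) < \infty$, and let $G^\circ$ be the identity component. We have shown that $G/G^\circ$ is topologically finitely generated. By the structure theory of connected locally compact groups \cite[\S4.13]{MZ}, $G^\circ$ is a product of a compact connected subgroup and finitely many copies of $\bR$. Each of these has a dense subgroup on two generators; for the compact factor, which is metrizable, this is a theorem of Schreier and Ulam \cite{SU}. Hence $d(G) \le d(G^\circ) + d(G/G^\circ) < \infty$.
\end{proof}

The following examples illustrate the hypotheses and the bounds in Theorems~\ref{intro:position} and~\ref{intro:characterization}.

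\begin{ex}\label{ex:sharp} \
\begin{enumerate}[(i)]
\item Let $G = \mathrm{SL}_2(\bQ_p)$, and let $A = B$ be the cocompact group of upper triangular matrices whose diagonal entries are integer powers of $p$. Then $J(g) = G$ for almost all $g$. However, the lower left entry of every element of $AgB$ is that of $g$ multiplied by a power of $p$, so $AgB$ is nowhere dense.
\item Let $G = \bQ^n_p \rtimes \bZ$, where $n \ge 2$ and a generator of $\bZ$ acts as multiplication by $p$. For $A = B = \bZ$ we have $\Res_G(A) = \bQ^n_p$, whereas $J(r) \le \bQ_pr \rtimes \bZ$ for all $r \in \bQ^n_p$. So the hypothesis on $B$ in Theorem~\ref{intro:position} cannot be dropped. Moreover, any $k$ elements of $G$ lie in $W \rtimes \bZ$ for a subspace $W$ of dimension at most $k$. Thus $d(G) \ge n$, although $\delta(G) = 1$.
\item Let $G = C^{\bZ}_2 \rtimes \bZ$, with the shift action. Then $c(G) = \delta(G) = 1$ and $G$ is not abelian, so the upper bound in Theorem~\ref{intro:characterization} is attained.
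\item Let $G = (C^{\bZ}_2)^\kappa \rtimes \bZ$, where $\kappa > 2^{\aleph_0}$ and $\bZ$ shifts each factor. Then $G$ is compactly generated and $\delta(G) = 1$, but $G$ is not separable. So second countability cannot be dropped from Theorem~\ref{intro:characterization}.
\end{enumerate}
\end{ex}

\subsection{Generators for the discrete residual}\label{sec:residual}

\begin{proof}[Proof of Theorem~\ref{intro:residual}]
Let $R = \Res_G(H)$, and let $S = S\inv$ be an equicontinuous generating set for $H$. By Theorem~\ref{thm:reid}(i), for each compact open subgroup $V$ of $R$, the groups $h(V)$ with $h \in H$ generate $R$. Countably many of them suffice, as $V$ has countable index. Letting $V$ run through a countable base of identity neighbourhoods, we obtain a countable symmetric subset $S_0$ of $S$ such that $H_0 = \langle S_0 \rangle$ preserves no proper open subgroup of $R$.

Let $U$ be a compact open subgroup of $R$. By equicontinuity, $U$ has an open subgroup $W$ such that $s(W) \le U$ for all $s \in S_0$. Write $U = FW$ with $F$ finite, and let $N$ be the group generated by the $H_0$-orbits of the elements of $F$. For $s \in S_0$ we have
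\[
s(NU) = Ns(F)s(W) \subseteq NU.
\]
Since $S_0$ is symmetric, the set $NU$ is $H_0$-invariant. Hence $\{x \in R \mid NUx = NU\}$ is an open $H_0$-invariant subgroup of $R$. It must be all of $R$, so $NU = R$.

Give $H_0$ the discrete topology and form the \tdlcsc group $L = R \rtimes H_0$. The action of $H_0$ on $L$ is equicontinuously generated, $\Res_L(H_0) = R$, and $B = N \rtimes H_0$ is cocompact in $L$. By Theorem~\ref{intro:position}(i), there is $r \in R$ such that $\langle H_0,rBr\inv \rangle$ is dense in $L$. This group is contained in $N' \rtimes H_0$, where $N'$ is generated by the $H_0$-orbits of the elements of $F \cup \{r\}$. As $R$ is open in $L$, it follows that $N'$ is dense in $R$. This proves the first assertion.

If $H$ is induced by a finitely generated subgroup $A$, then $\langle A,F,r \rangle$ is a finitely generated dense subgroup of $\ol{AR}$. The second assertion now follows from Theorem~\ref{thm:reid}(ii).
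\end{proof}

\subsection{Random tuples}\label{sec:random}

\begin{proof}[Proof of Theorem~\ref{intro:random}]
The tuples of a given length that generate a dense subgroup form a $G_\delta$ set, so the sets to which we apply Fubini's theorem are measurable.

(i) By Lemma~\ref{lem:cocompact}(ii), finitely many points $x_1,\dots,x_l$ of the support of $\mu$ generate a cocompact subgroup. By Lemma~\ref{lem:cocompact}(iii), they have open neighbourhoods $O_i$ such that $O_1 \times \dots \times O_l \subseteq \mc{C}_l(G)$. Let $\epsilon = \min_i \mu(O_i) > 0$. With probability at least $1 - l(1-\epsilon)^{n-1}$, each $O_i$ contains one of the first $n-1$ samples, so these samples generate a cocompact subgroup. In that event, adding the last sample almost surely produces a dense subgroup, by Corollary~\ref{cor:approximation}(iii).

(ii) Put $\mc{C} = \mc{C}_k(G)$. Then $\mc{X}$ is the union of the countably many $\Aut(F_n)$-translates of the nonempty open set $\mc{C} \times G^{n-k}$. By Corollary~\ref{cor:approximation}(iii), the group $\langle a,u \rangle$ is dense for almost all $(a,u) \in \mc{C} \times G$. This proves everything except ergodicity.

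Let $f$ be a bounded invariant measurable function on $\mc{X}$. For $(a,u) \in \mc{C} \times G$, Nielsen transformations show that the function $f(a,u,\cdot)$ on $G^{n-k-1}$ is invariant under left translation by $\langle a,u \rangle^{n-k-1}$. It is therefore essentially constant for almost all $(a,u)$. Thus on $\mc{C} \times G^{n-k}$, up to a null set, $f$ depends only on the coordinates $1,\dots,k,k+1$. Since $n \ge k+2$, by symmetry it also depends only on the coordinates $1,\dots,k,k+2$. Hence there is a function $f_0$ on $\mc{C}$ such that $f(a,z) = f_0(a)$ almost everywhere. For almost all $(a,b,z) \in \mc{C} \times \mc{C} \times G^{n-2k}$ we now have
\[
f_0(a) = f(a,b,z) = f(b,a,z) = f_0(b).
\]
So $f_0$ is essentially constant, and hence so is $f$.
\end{proof}

\section{Simple groups}

\subsection{Generation by conjugates}\label{sec:conjugates}

\begin{proof}[Proof of Theorem~\ref{intro:simple}]
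Let $G$ be a compactly generated, topologically simple, locally compact group. By the Kakutani--Kodaira theorem (see \cite[\S2.B]{CH}), $G$ has arbitrarily small compact normal subgroups with second-countable quotient, so $G$ is itself second-countable. If $G$ is discrete, it is finitely generated. Otherwise $\delta(G) = 0$, and Theorem~\ref{intro:characterization} applies. For $G \in \ms{S}$ we obtain $d(G) \le c(G)+1 \le \deg(G)+1$, which proves (i).

For (ii), let $G \in \ms{S}$. For $x \neq 1$, let $m(x)$ be the least number of conjugates of $x$ that generate a cocompact subgroup. The conjugacy class of $x$ generates a dense subgroup, so $m(x)$ is finite by Lemma~\ref{lem:cocompact}(ii). By Lemma~\ref{lem:cocompact}(iii), we have $m(x') \le m(x)$ for all $x'$ near $x$. If $A$ is a cocompact subgroup generated by $m(x)$ conjugates of $x$, then $\langle A,gAg\inv \rangle$ is dense for some $g \in G$, by Corollary~\ref{cor:approximation}(iii). Thus $2m(x)$ conjugates of $x$ generate a dense subgroup, and it remains to bound $m(x)$ independently of $x$.

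We first recover the known fact (see \cite{BEW} and \cite{CRW}) that no $x \neq 1$ has open centralizer. Otherwise, finitely many elements with open centralizer would generate a dense subgroup, so the centre of $G$ would be open. Then $G$ would have arbitrarily small open normal subgroups, which is impossible.

Fix a vertex $v$ of a Cayley--Abels graph. The group $G$ is not compact, since a topologically simple profinite group is finite. The kernel of the action on the graph is compact, so it is trivial. Let $U$ be the stabilizer of $v$ and let $W$ be the open subgroup of $U$ that fixes every neighbour of $v$. On the compact set $U \smallsetminus W$, the function $m$ is bounded, say by $m_0$. A nontrivial element of $U$ fixes some but not all vertices, so it fixes some vertex while moving one of its neighbours. It is therefore conjugate to an element of $U \smallsetminus W$. Hence $m \le m_0$ on $U \smallsetminus \{1\}$.

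Finally, given any $x \neq 1$, choose $y \in U \cap x\inv Ux$ that does not commute with $x$. Then $xyx\inv y\inv$ is a nontrivial element of $U$ that lies in $\langle x,yxy\inv \rangle$. It follows that $m(x) \le 2m_0$, so (ii) holds with $4m_0$ conjugates.
\end{proof}

\begin{rem}
Let $G \in \ms{S}$, let $U$ be a compact open subgroup and let $\Gamma$ be a finitely generated dense subgroup. Then $\Lambda = \Gamma \cap U$ is commensurated by $\Gamma$, and $G$ is the closure of $\Gamma$ in the symmetric group of $\Gamma/\Lambda = G/U$. Thus every group in $\ms{S}$ is a Schlichting completion of a finitely generated group.
\end{rem}

\subsection{Perfect groups whose small subgroups are free}

We now prepare for the proof of Theorem~\ref{intro:large_rank}. Arzhantseva and Ol'shanskii \cite{AO} showed that in a generic finitely presented group, the subgroups with few generators are free. We need a perfect group with this property. For completeness we give an explicit presentation and apply their method to it.

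\begin{prop}\label{prop:perfect}
For every positive integer $\ell$ there is a nontrivial finitely presented perfect group $Q$ in which every subgroup generated by at most $\ell$ elements is free.
\end{prop}

\begin{proof}
Let $L = 7\ell$. Define $Q$ by generators $x_j$, for $j \in \bZ/2^{L+1}\bZ$, and relators
\[
u_j = x_{j+2}\,x_{j+4}\,x_{j+8} \cdots x_{j+2^L}, \qquad v_j = x_{j+2^L} \cdots x_{j+4}\,x_{j+2}\,x_{j+1}.
\]
Comparing $u_j$ with $v_j$ shows that $x_{j+1}$ has trivial image in the abelianization, so $Q$ is perfect.

The relators are positive words of length $L$ or $L+1$, and no generator occurs twice in the same relator. Reading cyclically, the differences between consecutive indices are
\[
2,4,\dots,2^{L-1},\,2-2^L \ \text{ in } u_j, \qquad -2^{L-1},\dots,-2,-1,\,2^L-1 \ \text{ in } v_j.
\]
These numbers are distinct modulo $2^{L+1}$, so a word of length $2$ occurs at most once among the cyclic relators and their inverses. The presentation therefore satisfies the small cancellation condition $C'(\lambda)$ with $\lambda = 1/(L-1) \le 1/6$. By Greendlinger's lemma \cite[Theorem~V.4.4]{LS}, a nonempty reduced word that is trivial in $Q$ has a subword $w$ such that, for some $w'$, the word $ww'$ is a cyclic permutation of a relator or its inverse and $|w'| < 3\lambda|ww'|$. Here $3\lambda|ww'| \le 4$, so $|w'| \le 3$ and $|w| \ge L-3$. In particular, $x_0 \neq 1$ in $Q$.

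Let $H \le Q$ be generated by at most $\ell$ elements. Consider finite connected graphs $Y$, with oriented edges labelled by the generators, such that $b_1(Y) \le \ell$ and the labelling maps $\pi_1(Y)$ onto a conjugate of $H$. A wedge of subdivided circles is such a graph. Choose $Y$ with as few edges as possible. Then $Y$ has no vertex of valence $1$, and no two edges can be folded together, so reduced paths have reduced labels. We claim that $\pi_1(Y) \rightarrow Q$ is injective, which will prove that $H$ is free.

If not, then $Y$ contains a path $\gamma$ labelled by a word $w$ as above. The letters of $w$ involve distinct generators, so $\gamma$ uses no edge twice. It therefore passes through a vertex of valence $\nu \ge 3$ at most $\lfloor \nu/2 \rfloor \le \nu-2$ times. The sum of $\nu-2$ over all vertices is $2b_1(Y)-2 \le 2\ell-2$, so these passages cut $\gamma$ into at most $2\ell-1$ subpaths. Since $L-3 > 3(2\ell-1)$, one of them, say $\gamma_0$, has more than $3$ edges. The interior vertices of $\gamma_0$ have valence $2$, and none of them is an endpoint of $\gamma$.

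Attach a new path labelled $w'$ from the end of $\gamma$ to its beginning; if $w'$ is empty, identify these two vertices. This does not change the image of the fundamental group, and it increases $b_1$ by at most $1$. There is now a closed path whose label is trivial in $Q$ and which crosses $\gamma_0$ exactly once. Deleting the edges and interior vertices of $\gamma_0$ therefore leaves a connected graph with the same image, and it decreases $b_1$ by $1$. The resulting graph has fewer edges than $Y$, a contradiction.
\end{proof}

\subsection{A box product}\label{sec:box}

For the rest of the article, fix a positive integer $k$ and let $Q$ be given by Proposition~\ref{prop:perfect} with $\ell = 8k$. Let
\[
M = (Q \times Q) \rtimes \langle \sigma \rangle,
\]
where $\sigma$ is an involution that exchanges the factors. We call the conjugates of $\sigma$ in $M$ \defbold{swaps}. The swaps generate $M$: the normal closure of $\sigma$ contains $(a,a\inv)$ for all $a \in Q$, hence contains $([a,b],1)$ for all $a,b \in Q$, and $Q$ is perfect.

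The group $M$ acts faithfully and transitively on $X = M/\langle \sigma \rangle$. It is finitely generated, and it is generated by its point stabilizers, which have order $2$. In particular $M$ is discrete, and hence closed, in $\mathrm{Sym}(X)$. We can thus apply the following special case of Smith's theorem on box products. (Wreath products are also used as input for this construction in \cite{Uncountable}.)

\begin{thm}[{Smith, \cite[Theorem~1]{Smith}}]\label{thm:smith}
Let $M \le \mathrm{Sym}(X)$ be a nontrivial closed transitive permutation group that is compactly generated, has compact point stabilizers and is generated by them. Let $T$ be the regular tree of degree $|X|$. Then there is a closed subgroup $\mc{U}(M,M)$ of $\Aut(T)$ that preserves each part of the bipartition of $T$, and in which each vertex stabilizer induces a copy of the permutation group $M$ on the incident edges. In the permutation topology, $\mc{U}(M,M)$ is a nondiscrete, compactly generated, abstractly simple \tdlc group.
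\end{thm}

We measure the size of subgroups of $M$ as follows.

\begin{defn}
Let $H$ be a subgroup of $M$ that contains a swap. Let $F(H)$ be the projection of $H \cap (Q \times Q)$ to the first factor, and let $\rk(H)$ be the least number of generators of $F(H)$.
\end{defn}

Since $M = (Q \times Q)H$, conjugating $H$ in $M$ replaces $F(H)$ by a conjugate in $Q$. So $\rk(H)$ is invariant under conjugation.

\begin{lem}\label{lem:rank}
Let $H$ and $H'$ be subgroups of $M$ containing a common swap $\tau$, and let $g \in M$.
\begin{enumerate}[(i)]
\item We have $\rk\langle H,H' \rangle \le \rk(H) + \rk(H')$ and $\rk\langle H,g \rangle \le \rk(H)+2$. Moreover, $\rk(H) = 0$ if and only if $H = \langle \tau \rangle$.
\item If $\rk(H) \le 8k$, then the homomorphisms $H \rightarrow \bF_2$ that vanish on $\tau$ form a vector space of dimension at least $\rk(H)/2$.
\item We have $\rk(M) > 8k$.
\end{enumerate}
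\end{lem}

\begin{proof}
We may assume that $\tau = \sigma$. Then $H = (H \cap (Q \times Q)) \rtimes \langle \sigma \rangle$, and $F(H)$ is the smallest subgroup $F$ of $Q$ such that $H \le (F \times F) \rtimes \langle \sigma \rangle$. Part (i) follows.

In (ii), the group $F(H)$ is free of rank $r = \rk(H)$, so it maps onto $V = \bF^r_2$. Let $W$ be the image of $H \cap (Q \times Q)$ in $V \times V$. It is a $\sigma$-invariant subspace of dimension at least $r$. There is a surjective homomorphism from $H$ to $W/(\sigma-1)W$ that vanishes on $\sigma$. As $(\sigma-1)^2 = 0$ on $W$, this quotient has dimension at least $r/2$.

For (iii), note that $F(M) = Q$ is nontrivial and perfect, hence not free.
\end{proof}

\subsection{Simple groups that need many generators}\label{sec:large_rank}

Let $G = \mc{U}(M,M)$, acting on the tree $T$. Then $G$ is transitive on the edges of $T$ and inverts none of them. For each vertex $v$ of $T$ we have a surjective homomorphism $\pi_v: G_v \rightarrow M$, and for each edge $e$ at $v$, the stabilizer $G_e$ is the full preimage of a subgroup generated by a swap.

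\begin{defn}
A \defbold{model} is a connected graph $Z$ with an action of $G$, having finitely many orbits of edges and at least one edge, together with an equivariant graph morphism $\phi: Z \rightarrow T$ such that $G_e = G_{\phi(e)}$ for every edge $e$ of $Z$. For a vertex $z$ of a model, we define:
\begin{itemize}
\item $r(z) := \rk(\pi_{\phi(z)}(G_z))$;
\item $\nu(z)$, the number of $G_z$-orbits of edges at $z$;
\item $\rho(z)$, the dimension of the space of homomorphisms $G_z \rightarrow \bF_2$ that vanish on $G_e$ for every edge $e$ at $z$.
\end{itemize}
The vertex $z$ is \defbold{degenerate} if all edges at $z$ have the same image in $T$. These notions depend only on the orbit of $z$, and $\nu(z)$ is the valence of that orbit in the finite graph $Y = G \backslash Z$. The model is \defbold{small} if the following conditions hold:
\begin{enumerate}[(a)]
\item $b_1(Y) + \sum_y \rho(y) \le k$, where the sum is over the vertices of $Y$;
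\item there is at most one orbit of degenerate vertices;
\item $r(z) \le 8k$ for every vertex $z$.
\end{enumerate}
\end{defn}

The key observation is that condition (c) improves itself.

\begin{lem}\label{lem:improve}
In a small model, $r(z) \le 4k$ for every vertex $z$.
\end{lem}

\begin{proof}
Let $e$ be an edge at $z$. By (c) and Lemma~\ref{lem:rank}(ii), the homomorphisms $G_z \rightarrow \bF_2$ that vanish on $G_e$ form a space of dimension at least $r(z)/2$. They factor through $\pi_{\phi(z)}$, under which the stabilizer of each edge at $z$ has image of order $2$. So vanishing on the stabilizers of one further orbit of edges imposes at most one linear condition. Hence
\begin{equation}\label{eq:rank}
r(z) \le 2(\rho(z) + \nu(z) - 1).
\end{equation}
In particular, if $\nu(z) = 1$ and $\rho(z) = 0$, then $r(z) = 0$. In that case $G_z = G_e$, so $e$ is the only edge at $z$, and $z$ is degenerate.

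Now fix a vertex $y$ of $Y$, and let $n$ be the number of vertices of valence $1$ in $Y$ other than $y$. By the previous paragraph and (b), we have $n \le 1 + \sum_{y' \neq y}\rho(y')$. Since the sum of $\nu(y')-2$ over all vertices of $Y$ is $2b_1(Y)-2$, we also have $\nu(y) \le 2b_1(Y)+n$. Using (a), we obtain
\[
\rho(y) + \nu(y) - 1 \le 2b_1(Y) + \sum_{y'}\rho(y') \le 2k,
\]
and the lemma follows from (\ref{eq:rank}).
\end{proof}

\begin{lem}\label{lem:no_model}
There is no small model.
\end{lem}

\begin{proof}
Suppose that $(Z,\phi)$ is a small model with as few orbits of edges as possible.

If $\phi$ is injective on the edges at each vertex, then $\phi$ is injective, since $Z$ is connected and $T$ is a tree. It is also surjective, by edge-transitivity. So $G_z = G_{\phi(z)}$ for each vertex $z$, and $r(z) = \rk(M) > 8k$, contrary to (c).

Hence there are distinct edges $e$ and $e'$ at some vertex $z$ such that $\phi(e) = \phi(e')$. They have the same stabilizer. They lie in different orbits, because an element sending $e$ to $e'$ would fix $\phi(e)$ and hence fix $e$. Let $w$ and $w'$ be their other endpoints. These have the same image in $T$, and neither lies in the orbit of $z$.

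Form $Z'$ from $Z$ by identifying $ge$ with $ge'$ and $gw$ with $gw'$ for all $g \in G$. Edge stabilizers are unchanged and $\phi$ factors through $Z'$, so $Z'$ is a model with one orbit of edges fewer. We will show that it is small, contradicting the choice of $Z$.

A degenerate vertex of $Z'$ has only degenerate preimages, so (b) holds for $Z'$. At a vertex outside $Gw \cup Gw'$, neither the stabilizer nor the collection of stabilizers of incident edges changes, so $r$ and $\rho$ do not change. Let $w''$ be the common image of $w$ and $w'$ in $Z'$. There are two cases.

Suppose that $Gw \neq Gw'$. Then $G_{w''} = \langle G_w,G_{w'} \rangle$. Restricting homomorphisms to $G_w$ and $G_{w'}$ shows that $\rho(w'') \le \rho(w)+\rho(w')$. The quotient graph loses one edge and one vertex, so $b_1$ is unchanged and (a) holds. Both $G_w$ and $G_{w'}$ contain $G_e$, so their images in $M$ contain a common swap. By Lemmas~\ref{lem:rank}(i) and~\ref{lem:improve}, we have $r(w'') \le 4k+4k$, so (c) holds.

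Suppose instead that $w' = gw$ for some $g \in G$. Then $g$ fixes $\phi(w)$ and $G_{w''} = \langle G_w,g \rangle$, so $\rho(w'') \le \rho(w)+1$. The quotient graph loses one edge and no vertex, so $b_1$ decreases by $1$ and (a) holds. By the same two lemmas, $r(w'') \le 4k+2 \le 8k$, so (c) holds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro:large_rank}]
By Theorem~\ref{thm:smith}, $G$ is abstractly simple and belongs to $\ms{S}$. Suppose that $g_1,\dots,g_k \in G$ are not contained in a proper open subgroup. We will construct a small model, contradicting Lemma~\ref{lem:no_model}.

Fix a vertex $v$ of $T$ and let $I = \{i \mid g_iv \neq v\}$. This set is nonempty, since $G_v$ is a proper open subgroup. For $i \in I$, let $e_{i,1},\dots,e_{i,n_i}$ be the successive edges of the geodesic from $v$ to $g_iv$, and write $E_{i,j}$ for the stabilizer of $e_{i,j}$. Put
\[
H_{i,j} = \langle E_{i,j},E_{i,j+1} \rangle \qquad (i \in I, \; 0 < j < n_i).
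\]
Let $H_0$ be the subgroup of $G_v$ generated by the elements $g_i$ for $i \notin I$, together with the groups $E_{i,1}$ and $g\inv_iE_{i,n_i}g_i$ for $i \in I$.

The vertex set of $Z$ is the disjoint union of the coset spaces $G/H_0$ and $G/H_{i,j}$, and the edge set is the disjoint union of the coset spaces $G/E_{i,j}$. Write $z_0$ for the vertex $H_0$, and put
\[
z_{i,0} = z_0, \qquad z_{i,j} = H_{i,j} \quad (0 < j < n_i), \qquad z_{i,n_i} = g_iz_0.
\]
The edge $gE_{i,j}$ joins $gz_{i,j-1}$ to $gz_{i,j}$; this is well defined because $E_{i,j}$ fixes $z_{i,j-1}$ and $z_{i,j}$. There is an equivariant morphism $\phi: Z \rightarrow T$ with $\phi(z_0) = v$ and $\phi(E_{i,j}) = e_{i,j}$, and it preserves edge stabilizers.

The component of $Z$ containing $z_0$ meets every orbit of vertices. Its stabilizer contains the open subgroup $H_0$ and all of $g_1,\dots,g_k$, so it is equal to $G$ by our assumption. Thus $Z$ is connected, and so it is a model.

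The graph $G \backslash Z$ is a wedge of $|I|$ subdivided circles. For $0 < j < n_i$, the vertex $z_{i,j}$ is nondegenerate, with $\rho(z_{i,j}) = 0$ and $r(z_{i,j}) \le 2$. We have $\rho(z_0) \le k-|I|$. Finally, $\pi_v(H_0)$ is generated by at most $2k$ elements, one of which is a swap, so $r(z_0) \le 4k$ by Lemma~\ref{lem:rank}(i). Hence the model is small, which is the desired contradiction.

So any $k$ elements of $G$ lie in a proper open subgroup. Open subgroups are closed, so $d(G) > k$, and $d(G)$ is finite by Theorem~\ref{intro:simple}.
\end{proof}

\end{document}
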